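\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fr}{\mathfrak r}
\newcommand{\sw}{\mathsf w}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Riesz transforms and Meyer's inequality\\ on based path spaces}
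\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Meyer's inequality on the based path space of an arbitrary compact Riemannian manifold with Brownian motion measure. For every $1<p<\infty$ and every finite time interval, the $L^p$ norm of $df$ is equivalent to that of $L^{1/2}f$, where $L=d^*d$ is the Ornstein--Uhlenbeck operator of the damped metric. It follows that the Hodge decomposition of one-forms is bounded in $L^p$, and that the Ornstein--Uhlenbeck semigroup satisfies $L^p$ gradient estimates. In place of a curvature bound on the path space we use the order of time, as Elworthy and Yang did for $L^2$ cohomology. The torsion terms of top order in the Weitzenb\"ock formula can all be made triangular in time, and then an exponential weight makes them small.
\end{abstract}

\noindent\textbf{Keywords:} Riesz transform, Meyer's inequality, path space, Ornstein--Uhlenbeck operator, Malliavin calculus, torsion, Weitzenb\"ock formula, Hodge decomposition, Bellman function.\\
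\textbf{MSC2020:} 58J65, 60H07, 42B20, 58A14.

\section{Introduction}

\paragraph{A.}
For a function $f$ on $\R^n$, the norms $\|\nabla f\|_p$ and $\|(-\Delta)^{1/2}f\|_p$ are equivalent when $1<p<\infty$. This is the boundedness of the Riesz transform. Meyer \cite{Me} proved the same on the Wiener space, with the Ornstein--Uhlenbeck operator in place of $-\Delta$. His inequality identifies Sobolev spaces defined by derivatives with those defined by the operator, and much of Malliavin calculus rests on it.

On a complete manifold the inequality holds if the Bakry--\'Emery Ricci curvature is non-negative, and with a lower order term if that curvature is bounded below (Bakry \cite{Ba}). For $p>2$ some geometric hypothesis is needed. The Riesz transform on two copies of $\R^n$ joined by a neck is unbounded for large $p$ (Coulhon and Duong \cite{CDu}).

\paragraph{B.}
Let $M$ be a compact connected Riemannian manifold without boundary. Let $C_{x_0}$ be the space of continuous paths $\sigma:[0,T]\to M$ starting at $x_0$, with Brownian motion measure $\mu$. Functions on $C_{x_0}$ are differentiated along the Bismut tangent spaces, which are defined by Levi-Civita parallel translation. We give these spaces the damped inner product, as in \cite{FM,EL07,EL08,EY}. The result is a closed operator $d$ with domain $\D^{2,1}\subset L^2(\mu)$, and the Ornstein--Uhlenbeck operator $L=d^*d$.

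Integration by parts and the logarithmic Sobolev inequality were carried over from the Wiener space to $C_{x_0}$ in the 1990s \cite{Dr,FM,CHL}. Meyer's inequality was not. For $p>2$ we know of no proof of it over any manifold which is not flat. We show in Theorem \ref{th:main} that
\begin{equation}\label{eq:meyer}
C^{-1}\|L^{1/2}f\|_p\le\|df\|_p\le C\|L^{1/2}f\|_p ,\qquad 1<p<\infty,
\end{equation}
for every $M$ and every $T$, with $C=C(M,T,p)$.

\paragraph{C.}
The obstacle is torsion. In the presence of curvature, the bracket of two Bismut vector fields need not be a Bismut vector field \cite{CM}. Its extra component rotates the driving noise, and controlling such a rotation takes two derivatives. So the commutator of $d$ with $L$ contains, besides a curvature term, terms of the same order as the Laplacian on one-forms itself. These are neither small nor of one sign, and Bakry's theorem does not apply.

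\paragraph{D.}
Elworthy and Yang \cite{EY} met the same torsion when proving that closed $L^2$ one-forms on $C_{x_0}$ are exact. They overcame it with the temporal structure of the path space. They split two-tensors according to which of their two times is the later, differentiated adapted stochastic integrals by a commutation formula, and used the theorem of Elworthy and Li \cite{EL08} that on adapted two-vectors the torsion is a divergence.

We apply this idea to the commutator of $d$ with $L$. Write $df$ as a process $(U_s)_{0\le s\le T}$. Exchanging derivatives at times $s$ and $u$ produces a divergence which involves only the $U_r$ with $r>s\vee u$. By making such exchanges in a suitable order, we arrange that every error of top order in the equation for $U_s$ involves only the $U_r$ with $r>s$ (Proposition \ref{pr:weitz}). The error is thus of Volterra type. After multiplication of $U_s$ by $e^{\lambda s}$ it has relative size $\lambda^{-1/2}$, however large $T$ and the curvature may be. Since the bound on the error is pointwise, it can be absorbed in a Bellman function argument.

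\paragraph{E.}
Section \ref{sec:prelim} fixes notation, and Section \ref{sec:weitz} proves the Weitzenb\"ock formula for cylindrical functions. Section \ref{sec:core} extends the formula to the whole domain of $L$. Section \ref{sec:bilinear} contains the $L^p$ estimate. In Section \ref{sec:main} we deduce (\ref{eq:meyer}), gradient bounds for $e^{-tL}$, and an $L^p$ form of the Hodge decomposition of \cite{EY}.

\subsection{Paths on groups; earlier work}
If $M$ is a compact Lie group and a flat invariant connection replaces the Levi-Civita connection, the It\^o map identifies the calculus with that of the Wiener space; see Fang and Franchi \cite{FF}. In that setting (\ref{eq:meyer}) is Meyer's theorem.

For the Levi-Civita structure, the closest earlier results are the $L^2$ estimate for anticipating integrals of Cruzeiro and Fang \cite{CF97}, their Weitzenb\"ock formula for adapted fields \cite{CF01}, and the $L^p$ continuity of the divergence due to Elworthy and Li \cite{EL07}. Littlewood--Paley inequalities on path space were studied by Cruzeiro and Zhang \cite{CZ}. Lemmas \ref{le:comm} and \ref{le:cov} below are versions of results in \cite{CM,CF97,EL07,EL08}. We prove them because we need the exact form of their coefficients.

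The reduction of (\ref{eq:meyer}) to a bilinear estimate for Poisson semigroups follows Bakry \cite{Ba}. Our Bellman function is a smooth variant of that of Nazarov and Treil \cite{NT}. Carbonaro and Dragi\v cevi\'c used that function for Bakry's theorem \cite{CD13}, and showed that it tolerates perturbations of the principal part \cite{CD20}. Exponential weights are the usual device for Volterra equations, and finite dimensional conditioning is a usual device in domain questions for Dirichlet operators \cite{Eb}.

\section{The damped gradient and tame processes}\label{sec:prelim}

\paragraph{A.}
Embed $M$ isometrically in $\R^m$, with standard basis $e_1,\dots,e_m$. Repeated indices $i,j,k,l$ of components are summed. Let $P(x)$ be the orthogonal projection onto $T_xM$, and put $P_t=P(\sigma_t)$. For $v\in\R^m$ let $S(v)$ be the derivative of $P$ in the direction $Pv$. For tangent vectors $v,w$ we have $S(v)w=S(w)v$, since this is the second fundamental form. Let $b_t\in\R^m$ be the martingale part of $\sigma_t$.

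For $s\le t$ let $W_{s,t}:T_{\sigma_s}M\to T_{\sigma_t}M$ be damped parallel translation, defined by $\frac{D}{dt}W_{s,t}=-\frac12\Ric W_{s,t}$. Put $W_t=W_{0,t}$, and put $W_{s,t}=0$ for $s>t$. We extend $W_{s,t}$ and its inverse by zero on normal vectors, so that they are uniformly bounded matrices.

Let $H=L^2([0,T];\R^m)$. A function $f=F(\sigma_{t_1},\dots,\sigma_{t_N})$ with $F$ smooth on $(\R^m)^N$ is called cylindrical. Its damped gradient is
\begin{equation}\label{eq:grad}
D_sf=\sum_\nu W_{s,t_\nu}^*\nabla_\nu F ,\qquad Df\in H .
\end{equation}
The map $h\mapsto\int_0^\cdot W_{s,\cdot}h_s\,ds$ identifies the $h\in H$ which are tangent along $\sigma$ with the Bismut tangent space, isometrically for the damped inner product. Under this identification $Df$ is $df$.

We write $D_s^ef=\la D_sf,e\ra$ and $D^i_s=D_s^{e_i}$. The operator $D$ is closable. Functions with values in a separable Hilbert space $\mathsf K$ are differentiated componentwise. The domain of the closure is $\D^{2,1}(\mathsf K)$, with norm $\|\cdot\|_{2,1}$, and $|DF|$ is the Hilbert--Schmidt norm. Let $\delta=D^*$, so that $L=\delta D$. Constants $C$ depend only on $M$, its embedding, $T$ and, where it occurs, $p$.

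\paragraph{B.}
We use three known facts.
\begin{enumerate}
\item[(i)] If $a\in L^2(\mu;H)$ is adapted, then $\delta a=\int_0^T\la a_r,db_r\ra$ \cite{Dr,FM}.
\item[(ii)] If $a\in\D^{2,1}(H)$ is adapted and tangent along $\sigma$, then $\delta a\in\D^{2,1}$ and
\begin{equation}\label{eq:CF}
D^e_s\,\delta a=\la a_s,e\ra+\int_s^T\la D_s^ea_r,db_r\ra .
\end{equation}
This is the commutation formula of \cite{CF97}, in the form given in \cite[Lemma 3.2]{EY}.
\item[(iii)] The logarithmic Sobolev inequality $\operatorname{Ent}(f^2)\le C\,\E|Df|^2$ holds on $\D^{2,1}$ \cite{CHL}. In particular $L$ has a spectral gap above the constants.
\end{enumerate}
We also use the product rule
\begin{equation}\label{eq:product}
\delta(G\Phi)=G\,\delta\Phi-\la DG,\Phi\ra .
\end{equation}
Wherever we apply it, all its terms have moments of every order.

\paragraph{C.}
The matrix $W$ solves a linear It\^o equation
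\begin{equation}\label{eq:Weq}
dW_t=S(db_t)W_t+S_0(\sigma_t)W_t\,dt
\end{equation}
with $S_0$ smooth. Picard iteration and (\ref{eq:CF}) show that $W_t\in\D^{2,1}$ and that (\ref{eq:Weq}) may be differentiated. The result is the classical formula for the variation of parallel translation \cite{Dr,CM}. With $v_r=W_{s,r}e$ and $u\le t$, it reads
\begin{equation}\label{eq:DW}
D_s^eW_{u,t}=S(v_t)W_{u,t}+W_{u,t}S(v_u)+\int_u^tW_{r,t}\big(R(db_r,v_r)+\Lambda(v_r)\,dr\big)W_{u,r}.
\end{equation}
Here $R$ is the curvature tensor of $M$. The smooth tensor $\Lambda$ collects the derivative of $\Ric$ and the It\^o correction, and its form will not matter. In such integrals $W_{r,t}=W_tW_r^{-1}$, and $W_t$ is taken outside the It\^o integral. The first two terms of (\ref{eq:DW}) come from differentiating the projections in $W_{u,t}=P_tW_{u,t}P_u$.

\paragraph{D.}
A random variable $\Theta$ is \emph{sub-Gaussian} if $\E e^{c\Theta^2}<\infty$ for some $c>0$. The running maximum of an It\^o integral with bounded integrand is an example.

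Call a bounded adapted process $\alpha$ \emph{tame} if $\alpha_t\in\D^{2,1}$, $D_s\alpha_t=0$ for $s>t$, and $\sup_{s,t}|D_s\alpha_t|$ is sub-Gaussian. By (\ref{eq:DW}), smooth functions of $(\sigma_t,W_t)$ are tame, and these include the entries of $W_t^{-1}$. Sums, products and time integrals of tame processes are tame. So are the fundamental solution of a linear ordinary differential equation with tame coefficients, and its inverse. A \emph{tame kernel} on $\{s<u<r\}$ is one whose entries are finite sums of products $\alpha_s\beta_u\gamma_r$ of tame processes.

Only finitely many tame processes will occur. We fix one sub-Gaussian $\Theta\ge1$ which dominates their derivatives and the running maxima of their It\^o integrals against $b$. In particular $|D_sW_{u,t}|\le C\Theta$. The entropy inequality gives
\[
c\,\E\,\Theta^2f^2\le\operatorname{Ent}(f^2)+\E f^2\,\log\E e^{c\Theta^2}.
\]
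Applying this and (iii) to $f=|F|$, we get
\begin{equation}\label{eq:hardy}
\|\Theta F\|_2\le C\|F\|_{2,1},\qquad F\in\D^{2,1}(\mathsf K).
\end{equation}

\section{A Weitzenb\"ock formula which is triangular in time}\label{sec:weitz}

\subsection{Commutation of derivatives}
If $f$ is cylindrical, then $Df\in\D^{2,1}(H)$ by (\ref{eq:grad}) and (\ref{eq:DW}). The following lemma is a pointwise form of the fact that the torsion is a divergence \cite[Theorem 9.3]{EL08}.

\begin{lemma}\label{le:comm}
There are tame kernels $J^{ij}_{su}(r)\in T_{\sigma_r}M$ and $K^{ij}_{su}(r)$ on $\{s<u<r\}$, the second being a skew endomorphism of $T_{\sigma_r}M$, with the following property. Extend them by zero to $r<u$. Then for cylindrical $f$ and $s<u$,
\begin{equation}\label{eq:comm}
[D^i_s,D^j_u]f=\la D_uf,S(W_{s,u}e_i)e_j\ra+\int_u^T\la J^{ij}_{su}(r),D_rf\ra\,dr+\delta\big(K^{ij}_{su}Df\big).
\end{equation}
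\end{lemma}

\begin{proof}
Put $v_r=W_{s,r}e_i$ and $w_r=W_{u,r}e_j$. The second derivatives of $F$ cancel in the commutator, which therefore equals $\sum_\nu\la\nabla_\nu F,\xi_{t_\nu}\ra$ with
\[
\xi_t=D_s^iW_{u,t}e_j-D^j_uW_{s,t}e_i .
\]
This vanishes for $t<u$. For $t>u$ we use (\ref{eq:DW}), the symmetry of $S$, and the Bianchi identity $R(\cdot,v)w-R(\cdot,w)v=-R(v,w)$. They give
\begin{equation}\label{eq:xi}
\xi_t=W_{u,t}S(v_u)e_j+\int_u^tW_{r,t}\big(-R(v_r,w_r)\,db_r+(\Lambda(v_r)w_r-\Lambda(w_r)v_r)\,dr\big).
\end{equation}

Now let $K_r$ be any skew endomorphism of $T_{\sigma_r}M$ which is tame on $[u,T]$ and zero before $u$. Expand $\delta(K\,Df)$ by (\ref{eq:product}). The second derivatives of $F$ cancel because $K$ is skew. We are left with $\sum_\nu\la\nabla_\nu F,\zeta_{t_\nu}\ra$, where $\la\zeta_t,e\ra=\delta(KW_{\cdot,t}^*e)$. Writing $W_{r,t}=W_tW_r^{-1}$ and using (i) and (\ref{eq:product}) again,
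\[
\zeta_t=-\int_u^tW_{r,t}K_r\,db_r+\int_u^t(D_r^kW_t)W_r^{-1}K_re_k\,dr .
\]
Insert (\ref{eq:DW}) in the last term. The tensor $e_k\otimes K_re_k$ is skew, so the terms containing $S$ vanish. Define the skew tensor
\[
G_r=\int_u^rW_{r',r}e_k\otimes W_{r',r}K_{r'}e_k\,dr' ,
\]
and write $R(v\otimes w)=R(v,w)$ and $\Lambda(v\otimes w)=\Lambda(v)w$. The stochastic Fubini theorem and the Bianchi identity give
\begin{equation}\label{eq:zeta}
\zeta_t=\int_u^tW_{r,t}\big(-(K_r+\tfrac12R(G_r))\,db_r+\Lambda(G_r)\,dr\big).
\end{equation}

We choose $K$ so that the stochastic integrals in (\ref{eq:xi}) and (\ref{eq:zeta}) agree. This requires $K_r=R(v_r\otimes w_r-\frac12G_r)$, which is automatically skew. In terms of $q_r=(W_r^{-1})^{\otimes2}(v_r\otimes w_r-\frac12G_r)$, the requirement is $K_r=R(W_r^{\otimes2}q_r)$, where
\[
\dot q_r=-\tfrac12\,W_r^{-1}e_k\otimes W_r^{-1}R(W_r^{\otimes2}q_r)e_k,\qquad q_u=W_s^{-1}e_i\otimes W_u^{-1}e_j .
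\]
This is a linear equation whose coefficients are tame and do not depend on $s$ or $u$. If $\Xi$ is its fundamental solution, then $q_r=\Xi_r\Xi_u^{-1}q_u$. Hence $K$ and $G$ are tame kernels. Subtracting (\ref{eq:zeta}) from (\ref{eq:xi}) gives (\ref{eq:comm}), with $J=\Lambda(v)w-\Lambda(w)v-\Lambda(G)$.
\end{proof}

For $s>u$ we put $J^{ij}_{su}=-J^{ji}_{us}$ and $K^{ij}_{su}=-K^{ji}_{us}$. Both kernels are then supported in $r>s\vee u$.

\subsection{The covariance of two divergences}
Call $\Phi\in\D^{2,1}(H)$ \emph{elementary} if it is a finite sum of terms $\varphi h$, with $\varphi$ cylindrical and $h\in H$ a step function. Such $\Phi$ are dense. A bilinear form on $\D^{2,1}(H)$ is of \emph{lower order} if its value at $(\Psi,\Phi)$ is bounded by
\[
C\,\E\big(|\Psi||\Phi|+|\Psi||D\Phi|+|D\Psi||\Phi|\big).
\]

\begin{lemma}\label{le:cov}
The divergence $\delta$ maps $\D^{2,1}(H)$ continuously into $L^2$. Up to a form of lower order, $\E(\delta\Psi\,\delta\Phi)$ equals
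\begin{equation}\label{eq:cov}
\E\iint D^i_s\Psi^j_u\,D^j_u\Phi^i_s\,ds\,du+\E\iiint\la K^{ij}_{su}(r)D_r\Phi_s^i,D_r\Psi_u^j\ra\,dr\,ds\,du .
\end{equation}
\end{lemma}

\begin{proof}
Take $\Psi$ elementary and $\Phi=\varphi h$. Then $\delta\Phi=\varphi\,\delta(Ph)-\la D\varphi,h\ra$. Differentiate this, applying (\ref{eq:CF}) to $a=Ph$:
\begin{align*}
D^j_u\delta\Phi={}&\delta(hD^j_u\varphi)+(P_u\Phi_u)^j+\varphi\int_u^T\la S(W_{u,s}e_j)h_s,db_s\ra\\
&+\int_0^Th^i_s\,[D^i_s,D^j_u]\varphi\,ds .
\end{align*}
Multiply by $\Psi^j_u$, integrate in $u$ and take expectations. The left side becomes $\E(\delta\Psi\,\delta\Phi)$.

On the right, the first term gives the first term of (\ref{eq:cov}) by duality. The second is of lower order. By (i), the third gives
\[
\E\iint_{u<s}\Big(\la D_s\Psi_u^j,S(W_{u,s}e_j)\Phi_s\ra+\Psi^j_u\la D_s\varphi,S(W_{u,s}e_j)h_s\ra\Big)\,ds\,du ,
\]
and the first summand here is of lower order.

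In the fourth term use Lemma \ref{le:comm}. On $\{u<s\}$ we have $[D^i_s,D^j_u]=-[D^j_u,D^i_s]$, and the part containing $S$ cancels the second summand above exactly. On $\{s<u\}$ the part containing $S$ is bounded by $C\,\E|\Psi||D\Phi|$, and so is the part containing $J$ on both regions. The part containing $K$ gives the second term of (\ref{eq:cov}) by duality.

This proves the formula for elementary $\Psi$ and $\Phi$. Since $K$ is bounded, taking $\Psi=\Phi$ gives $\|\delta\Phi\|_2\le C\|\Phi\|_{2,1}$. The general case follows by density.
\end{proof}

In particular cylindrical functions belong to $\Dom L$.

\subsection{Ordering the times}
A bilinear form on $\D^{2,1}(H)$ is \emph{triangular} if its value at $(\Psi,\Phi)$ is bounded by
\begin{equation}\label{eq:triangular}
C\,\E\int_0^T\Big(\int_s^T\big(|D\Psi_r|+\Theta|\Psi_r|\big)^2dr\Big)^{1/2}|D\Phi_s|\,ds .
\end{equation}
Here $|D\Psi_r|^2=\int_0^T|D_u\Psi_r|^2du$. Such a form is continuous, by (\ref{eq:hardy}).

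\begin{proposition}\label{pr:weitz}
There is a bilinear form $\fr$ on $\D^{2,1}(H)$, the sum of a triangular form and a form of lower order, such that for cylindrical $f$, $U=Df$ and $\Phi\in\D^{2,1}(H)$,
\begin{equation}\label{eq:weitz}
\E(Lf\,\delta\Phi)=\E\la DU,D\Phi\ra+\fr(U,\Phi).
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may take $\Phi$ elementary. Each term which we assign to $\fr$ will be an explicit bilinear expression in $(U,DU)$ and $(\Phi,D\Phi)$. It then makes sense, with the same bound, for any $\Psi$ in place of $U$.

Apply Lemma \ref{le:cov} with $\Psi=U$. In the first and second terms of (\ref{eq:cov}) substitute, respectively,
\[
D^i_sU^j_u=D^j_uU^i_s+[D^i_s,D^j_u]f,\qquad D^k_rU^j_u=D^j_uU^k_r-[D^j_u,D^k_r]f .
\]
The term $D^j_uU^i_s$ produces $\E\la DU,D\Phi\ra$. The term $D^j_uU^k_r$ produces a triangular form, because $K^{ij}_{su}(r)=0$ unless $r>s$. Expand the two commutators by Lemma \ref{le:comm}. The parts containing $S$ or $J$ are bounded by $C\,\E|U||D\Phi|$. There remain
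\begin{align*}
T_1&=\E\iint\delta(K^{ij}_{su}U)\,D^j_u\Phi^i_s\,ds\,du,\\
T_2&=-\E\iiint_{r>s\vee u}\delta(K^{jk}_{ur}U)\,\big(K^{ij}_{su}(r)D_r\Phi^i_s\big)^k\,dr\,ds\,du .
\end{align*}

In both, move $\delta$ onto the other factor by duality. In $T_2$ this creates a derivative $D_{r'}$ with $r'>r$, which annihilates $K^{ij}_{su}(r)$. The variable $u$ now occurs in $T_2$ only through the kernels. Integrating it over $(0,s)$ and $(s,r)$ leaves a tame kernel on $\{s<r<r'\}$. Rename $(r,r')$ as $(u,r)$. Then $T_1$ and $T_2$ are both finite sums of expressions
\begin{equation}\label{eq:T}
\iint_{s<r}\int_I\E\big(G\,\beta_u\,D^k_rD^j_u\Phi^i_s\big)\,du\,ds\,dr,\qquad G=\alpha_s\gamma_rU_r^l .
\end{equation}
Here the component indices are fixed, $\alpha,\beta,\gamma$ are tame, and $I$ is $(0,s)$ or $(s,r)$. In either case $u<r$.

We exchange the derivatives once more, writing $D^k_rD^j_u=D^j_uD^k_r-[D^j_u,D^k_r]$. For the first part, duality gives
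\[
\int_I\E\big(G\beta_uD^j_uD^k_r\Phi^i_s\big)du=\E\big(D^k_r\Phi^i_s\;\delta(G\beta\mathbf 1_Ie_j)\big),
\]
and by (\ref{eq:product})
\[
|\delta(G\beta\mathbf 1_Ie_j)|=\Big|G\int_I\beta_u\,db^j_u-\int_I\beta_uD^j_uG\,du\Big|\le C\big(|DU_r|+\Theta|U_r|\big).
\]
Since $r>s$, the Cauchy--Schwarz inequality in $r$ shows that this part is triangular.

For the commutator, apply Lemma \ref{le:comm} to the cylindrical function $\Phi^i_s$. The parts containing $S$ or $J$ are again of lower order. The part containing $K$ is
\[
\E\big(G\beta_u\,\delta(K^{jk}_{ur}D\Phi^i_s)\big)=\E\int_r^T\alpha_s\beta_u\gamma_r\,\la K^{jk}_{ur}(r')D_{r'}\Phi^i_s,D_{r'}U^l_r\ra\,dr',
\]
because $D_{r'}$ annihilates $\alpha_s\beta_u\gamma_r$ for $r'>r$. This is at most $C\,\E|D\Phi_s||DU_r|$, so it too contributes a triangular form.
\end{proof}

\subsection{Exponential weights}
For $\kappa\ge1$ and $F,\Phi\in\D^{2,1}(\mathsf K)$ put
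\[
\fa_0(F,\Phi)=\E\big(\la DF,D\Phi\ra+\kappa^2\la F,\Phi\ra\big),\qquad \N F=|DF|+(\kappa+\Theta)|F| .
\]
By (\ref{eq:hardy}) there is a constant $C_0$, independent of $\kappa$, such that
\begin{equation}\label{eq:C0}
\E(\N F)^2\le C_0\,\fa_0(F,F).
\end{equation}
For $\varepsilon\le1/(2C_0)$, we call a bilinear form $\fa=\fa_0+\fs$ \emph{$\varepsilon$-admissible} if
\[
|\fs(F,\Phi)|\le\varepsilon\,\E(\N F\,\N\Phi).
\]
Such a form is bounded on $\D^{2,1}(\mathsf K)$ and satisfies $\fa(F,F)\ge\frac12\fa_0(F,F)$. So it defines an invertible m-sectorial operator $\A$ on $L^2(\mu;\mathsf K)$, by $\E\la\A F,\Phi\ra=\fa(F,\Phi)$. The transposed form is also $\varepsilon$-admissible, and defines $\A^*$.

\begin{corollary}\label{co:weight}
Given $0<\varepsilon\le1/(2C_0)$, there are $\lambda,\kappa\ge1$ and an $\varepsilon$-admissible form $\fa$ on $\D^{2,1}(H)$ with the following property. If $\sw$ denotes multiplication by $e^{\lambda s}$ on $H$, then for cylindrical $f$ and all $\Phi\in\D^{2,1}(H)$,
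\begin{equation}\label{eq:weak}
\fa(\sw Df,\Phi)=\E\big((\kappa^2+L)f\;\delta(\sw\Phi)\big).
\end{equation}
Consequently, for cylindrical $f$,
\begin{equation}\label{eq:apriori}
\|Df\|_{2,1}\le C\|(1+L)f\|_2 .
\end{equation}
\end{corollary}

\begin{proof}
Put $\fs(F,\Phi)=\fr(\sw^{-1}F,\sw\Phi)$. Then (\ref{eq:weak}) follows from (\ref{eq:weitz}). For any function $g\ge0$,
\[
\int_0^Te^{2\lambda s}\int_s^Te^{-2\lambda r}g_r\,dr\,ds\le\frac1{2\lambda}\int_0^Tg_r\,dr .
\]
So by (\ref{eq:triangular}) the triangular part of $\fs$ is at most $C\lambda^{-1/2}\,\E(\N F\,\N\Phi)$. The part of lower order is at most $Ce^{\lambda T}\kappa^{-1}\E(\N F\,\N\Phi)$. Choose first $\lambda$ and then $\kappa$.

For (\ref{eq:apriori}), fix $\varepsilon=1/(2C_0)$ and take $\Phi=\sw Df$ in (\ref{eq:weak}). Then use coercivity and the continuity of $\delta$.
\end{proof}

\section{The domain of $L$}\label{sec:core}

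We need (\ref{eq:weak}) for resolvents of $L$, which are not cylindrical. To approximate them we solve the resolvent equation on a fine partition of $[0,T]$. The point to check is that $L$ nearly preserves the functions of the path at the partition times.

\subsection{Short bridges}
Let $[a,c]\subset[0,T]$ have length $\tau\le1$, and put $\rho=\tau^{3/8}$. Define
\[
w=W_{a,c},\qquad\Gamma=\int_a^cW_{s,c}W_{s,c}^*\,ds .
\]
Define also a tensor $w'$ and a vector $z$ by
\[
D^e_sw=w'(W_{s,a}e)\quad(s<a),\qquad\la z,e\ra=\delta(\mathbf 1_{(a,c)}W_{\cdot,c}^*e).
\]
By (\ref{eq:DW}) and (\ref{eq:product}) these four quantities depend only on the path on $[a,c]$. Explicitly,
\begin{equation}\label{eq:z}
z=w\int_a^cW_{a,s}^{-1}db_s-\int_a^c(D^j_sw)W_{a,s}^{-1}e_j\,ds .
\end{equation}

\begin{lemma}\label{le:bridge}
Condition on $\sigma_a=x$ and $\sigma_c=y$, where $|x-y|\le\rho$. In the conditional $L^4$ norm, each of $w,w',z$ is within $C\rho^2$ of its conditional mean, and $\Gamma$ is within $C\tau\rho$ of its conditional mean.
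\end{lemma}

\begin{proof}
Write $O(\epsilon)$ for a quantity whose conditional $L^r$ norm is at most $C_r\epsilon$ for every $r<\infty$. Let $p_t$ be the heat kernel and put $\ell_t=\log p_{c-t}(\cdot,y)$. Under the conditioning, $db=db'+\nabla\ell_t(\sigma_t)\,dt$, where $b'$ is a martingale with the same bracket as $b$ \cite[Chapter 5]{Hs}. It\^o's formula gives
\[
\frac12\int_a^t|\nabla\ell|^2=\ell_t(\sigma_t)-\ell_a(x)-\int_a^t\la\nabla\ell,db'\ra .
\]
With $n=\dim M$, we have the Gaussian bounds \cite{LY}
\[
p_t\le Ct^{-n/2},\qquad p_\tau(x,y)\ge C^{-1}\tau^{-n/2}e^{-C|x-y|^2/\tau}.
\]
At $t=c-2^{-j}\tau$ they give $\ell_t(\sigma_t)-\ell_a(x)\le C(j+\rho^2/\tau)$. By the Burkholder--Davis--Gundy inequality, $\int_a^t|\nabla\ell|^2=O(j+\rho^2/\tau)$ at these times. Apply the Cauchy--Schwarz inequality on each dyadic interval and sum over $j$. This gives $\int_a^c|\nabla\ell|=O(\rho)$. Hence, for adapted $\alpha$,
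\[
\sup_t|\alpha_t|=O(\epsilon)\quad\Longrightarrow\quad\sup_t\Big|\int_a^t\alpha\,db\Big|=O(\epsilon\rho).
\]

Let $\alpha_t$ be a smooth function of $(\sigma_a,\sigma_t,W_{a,t})$. By It\^o's formula and the last estimate, $\sup_t|\alpha_t-\alpha_a|=O(\rho)$. Since $b_c-b_a=y-x+O(\tau)$, a second application gives
\[
\int_a^c\alpha\,db=\alpha_a(y-x)+O(\rho^2).
\]
Use this in (\ref{eq:Weq}) for $w$, in (\ref{eq:DW}) for $w'$, and in (\ref{eq:z}) for $z$. The integrals with respect to time in these formulae are $O(\tau)$, and $\tau\le\rho^2$. In each case we obtain a function of $(x,y)$ plus $O(\rho^2)$. Finally $W_{s,c}=P(y)+O(\rho)$, so $\Gamma=\tau P(y)+O(\tau\rho)$.
\end{proof}

\subsection{Conditioning on a partition}
Let $\tau=T/N\le1$ and $t_k=k\tau$. Write $\sigma_\pi=(\sigma_{t_1},\dots,\sigma_{t_N})$, and let $\E_\pi$ denote conditional expectation given $\sigma_\pi$. Put $\Delta_k=\sigma_{t_k}-\sigma_{t_{k-1}}$, and keep $\rho=\tau^{3/8}$.

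\begin{lemma}\label{le:consistent}
If $f=F(\sigma_\pi)$ is cylindrical and vanishes wherever $\max_k|\Delta_k|>\rho$, then
\[
\|Lf-\E_\pi Lf\|_2\le C\tau^{1/4}\|Df\|_{2,1}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal G_k$ be generated by the path outside $(t_{k-1},t_k)$. Write $\E_k$ and $\Var_k$ for the conditional mean and variance given $\mathcal G_k$. Given $\sigma_\pi$, the $N$ bridges are independent. So the Efron--Stein inequality \cite{ES} gives
\begin{equation}\label{eq:ES}
\|Lf-\E_\pi Lf\|_2^2\le\sum_k\E\Var_k(Lf).
\end{equation}
Since $Lf=0$ where $\max_k|\Delta_k|>\rho$, we may use Lemma \ref{le:bridge} in each term.

Fix $k$ and put $a=t_{k-1}$, $c=t_k$ and $U=Df$. The vectors
\[
V=\sum_{\nu\ge k}W_{c,t_\nu}^*\nabla_\nu F,\qquad U'_s=\sum_{\nu<k}W_{s,t_\nu}^*\nabla_\nu F
\]
are $\mathcal G_k$-measurable, and
\begin{equation}\label{eq:U}
U_s=U'_s+W_{s,a}^*w^*V\quad(s<a),\qquad U_u=W_{u,c}^*V\quad(a<u<c).
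\end{equation}
Let $Y$ be one of $V$, $U'_r$ or $\nabla_\nu F$. By (\ref{eq:grad}) and (\ref{eq:DW}), for $s<c$,
\[
D^e_sY=\partial Y(W_{s,c}e)+\partial'_sY(e).
\]
The linear map $\partial Y$ on $T_{\sigma_c}M$ accounts for the dependence of $Y$ on the path after $c$. The linear map $\partial'_sY$ accounts for its dependence on the path before $a$, and vanishes for $s>a$. Both maps are $\mathcal G_k$-measurable.

Compute $Lf=\delta U$ by (\ref{eq:product}), treating the intervals $(0,a)$, $(a,c)$ and $(c,T)$ separately. The last contributes a $\mathcal G_k$-measurable term. Define $Z$ by $\la Z,e\ra=\delta(W_{\cdot,a}^*e)$. Then $Z$ is $\mathcal G_k$-measurable, and $|Z|\le C\Theta$ by (\ref{eq:z}) applied on $[0,a]$. Put $v_s^j=W_{s,a}e_j$. Up to $\mathcal G_k$-measurable terms, $Lf$ equals
\begin{equation}\label{eq:Lf}
\Big\la wZ+z-\int_0^aw'(v^j_s)v^j_s\,ds,\;V\Big\ra-\tr(\Gamma\,\partial V)-\int_0^aQ_s(w)\,ds,
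\end{equation}
where
\[
Q_s(w)=\la\partial U'_s(wv^j_s),e_j\ra+\la wv^j_s,\;\partial'_sV(e_j)+\partial V(wv^j_s)\ra .
\]

The coefficients of the quadratic polynomial $Q_s$ are $\mathcal G_k$-measurable. Its derivatives are expressed by
\[
Y^1_s(w)=\partial U'_s+W_{s,a}^*w^*\partial V,\quad Y^2_s(w)=P_c(\partial'_sV+\partial V\,wW_{s,a}),\quad Y^3=P_c\,\partial V .
\]
Indeed, Taylor's formula about $\bar w=\E_kw$ gives
\begin{equation}\label{eq:Q}
|Q_s(w)-Q_s(\bar w)|\le C|w-\bar w|\big(|Y^1_s(\bar w)|+|Y^2_s(\bar w)|\big)+C|w-\bar w|^2|Y^3| .
\end{equation}
Since $Y^1_s$ and $Y^2_s$ are affine, $|Y^i_s(\bar w)|^2\le\E_k|Y^i_s(w)|^2$ for $i=1,2$.

These three quantities are essentially second derivatives of $f$. Let $s<a$ and $u,u'\in(a,c)$. Differentiating (\ref{eq:U}) shows that, with errors bounded by $C\Theta|V|$,
\[
D_uU_s\approx Y^1_s(w)W_{u,c},\qquad D_sU_u\approx W_{u,c}^*Y^2_s(w),\qquad D_{u'}U_u\approx W_{u,c}^*Y^3W_{u',c}.
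\]
The maps $W_{u,c}$ have bounded inverses on the tangent spaces. In particular $|V|\le C|U_u|$. Put
\[
I_k=\int_a^c\Big(\Theta^2|U_u|^2+\int_0^T\big(|D_uU_s|^2+|D_sU_u|^2\big)ds\Big)du .
\]
Averaging over $u$ and $u'$, we obtain
\[
\Theta^2|V|^2+\int_0^a\big(|Y^1_s(w)|^2+|Y^2_s(w)|^2\big)ds\le C\tau^{-1}I_k,\qquad|Y^3|^2\le C\tau^{-2}I_k .
\]
Now (\ref{eq:Lf}), (\ref{eq:Q}) and Lemma \ref{le:bridge} give
\[
\E\Var_k(Lf)\le C\big(\rho^4\tau^{-1}+\rho^8\tau^{-2}+\rho^2\big)\,\E I_k\le C\tau^{1/2}\,\E I_k .
\]
By (\ref{eq:hardy}), $\sum_k\E I_k\le C\|U\|_{2,1}^2$. The lemma follows from (\ref{eq:ES}).
\end{proof}

Fix a smooth function $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\begin{proposition}\label{pr:core}
Cylindrical functions form a core for $L$. Hence $Df\in\D^{2,1}(H)$ and (\ref{eq:weak}) holds for every $f\in\Dom L$.
\end{proposition}

\begin{proof}
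Let $g$ be a cylindrical function whose times are dyadic multiples of $T$. Such $g$ are dense in $L^2$, so it is enough to approximate $g$ by functions $(1+L)f$ with $f$ cylindrical. Let $N\to\infty$ through large powers of $2$.

For $f=F(\sigma_\pi)$ we have $\E|Df|^2=\int_{M^N}\la a_\pi\nabla F,\nabla F\ra\,d\mu_\pi$. The law $\mu_\pi$ of $\sigma_\pi$ has a smooth positive density. The coefficient $a_\pi$ is positive definite by (\ref{eq:grad}). It is smooth, being the conditional expectation of a smooth Wiener functional given the non-degenerate functional $\sigma_\pi$ \cite[Chapter V]{IW}. By elliptic theory on $M^N$ there is a cylindrical $f=F(\sigma_\pi)$ with
\[
\E_\pi(1+L)f=g,\qquad\|f\|_\infty\le\|g\|_\infty,\qquad\|Df\|_2\le\|g\|_2 .
\]

To apply Lemma \ref{le:consistent} we cut off large increments. Put
\[
\chi=\prod_k\psi(2|\Delta_k|^2/\rho^2),\qquad\chi_1=\sum_k\big(1-\psi(4|\Delta_k|^2/\rho^2)\big).
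\]
The event $E=\{\max_k|\Delta_k|\ge\rho/2\}$ has probability at most $CNe^{-c\tau^{-1/4}}$. The functions $1-\chi$, $D\chi$, $D^2\chi$, $\chi_1$ and $D\chi_1$ are bounded by $C\tau^{-C}\Theta\mathbf 1_E$. So their $L^2$ norms are \emph{negligible}, by which we mean smaller than any power of $\tau$. By Lemma \ref{le:cov}, $\|L\chi\|_2$ is negligible too.

Also $|D\chi|^2\le C\tau^{-C}\chi_1$. Testing the equation for $f$ against $\chi_1f$ gives
\[
\E\,\chi_1|Df|^2=\E\big((g-f)f\chi_1\big)-\E\big(f\la Df,D\chi_1\ra\big),
\]
which is negligible. Hence $\|\la D\chi,Df\ra\|_2$ is negligible. For $\tilde f=\chi f$ we conclude that
\[
\E_\pi(1+L)\tilde f=\chi g+\E_\pi\big(fL\chi-2\la D\chi,Df\ra\big)\longrightarrow g\quad\text{in }L^2 .
\]
Lemma \ref{le:consistent} and (\ref{eq:apriori}) now give
\[
\|(1+L)\tilde f-g\|_2\le o(1)+C\tau^{1/4}\|(1+L)\tilde f\|_2 ,
\]
and so $(1+L)\tilde f\to g$. The second assertion follows by taking limits in (\ref{eq:apriori}) and (\ref{eq:weak}).
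\end{proof}

\section{A bilinear estimate}\label{sec:bilinear}

Let $\A$ be the operator of an $\varepsilon$-admissible form. The semigroup $e^{-y\sqrt\A}$ is analytic and decays exponentially. The \emph{Poisson extension} $F(y)=e^{-y\sqrt\A}F_0$ is smooth in $y>0$ with values in $\Dom\A$, and satisfies $F''=\A F$. Moreover $y\|F'(y)\|_2\to0$ as $y\to0$. We write $\bar DF=(F',DF)$.

\begin{proposition}\label{pr:bilinear}
Let $p\ge2$ and $1/p+1/q=1$. There is an $\varepsilon_p>0$, independent of $\kappa$, with the following property. Let $\fa_1=\fa_0+\fs_1$ and $\fa_2=\fa_0+\fs_2$ be $\varepsilon_p$-admissible forms on $\D^{2,1}(\mathsf K_1)$ and $\D^{2,1}(\mathsf K_2)$. Let $F$ and $G$ be the corresponding Poisson extensions of bounded functions $F_0$ and $G_0$. Then
\[
\int_0^\infty\E\,|\bar DF|\,|\bar DG|\;y\,dy\le C\|F_0\|_p\|G_0\|_q .
\]
\end{proposition}

\begin{proof}
Let $\B$ be a $C^2$ function on $\mathsf K_1\times\mathsf K_2$ with bounded Hessian, which vanishes at $0$ together with its gradient. Put $Z=(F,G)$. Differentiate $\E\,\B(Z(y))$ twice and use the equations for $F$ and $G$. Integrating against $y\,dy$, we obtain
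\begin{multline}\label{eq:energy}
\E\,\B(Z(0))=\int_0^\infty\Big\{\E\big(\B''(Z)(\bar DZ,\bar DZ)+\kappa^2\la\nabla\B(Z),Z\ra\big)\\
+\fs_1(F,\partial_F\B)+\fs_2(G,\partial_G\B)\Big\}\,y\,dy .
\end{multline}
The choice $\B=|Z|^2$ and coercivity show that $\|Z'\|_2^2+\|Z\|_{2,1}^2$ is integrable against $y\,dy$. Hence all the integrals below are finite.

For $0<\eta<1$ define the regularised norm
\[
|X|_\eta=\Big(\frac{\eta+|X|^2}{1+\eta|X|^2}\Big)^{1/2}\in[\eta^{1/2},\eta^{-1/2}].
\]
Its logarithmic derivative with respect to $\log|X|$ lies in $[0,1]$. With $\eta'=\eta^{q-1}$, put
\[
\omega_F=|F|_{\eta'}^{\,p-2},\qquad\omega_G=|G|_\eta^{\,q-2},\qquad\theta=1/\omega_G .
\]
Constants below do not depend on $\eta$ or $\kappa$.

\smallskip
\emph{Step 1: each function separately.}
Let $\B_1$ be the radial function of $F$ with $\B_1(0)=0$ and gradient $\omega_FF$. Its Hessian lies between $\omega_F$ and $(p-1)\omega_F$. Thus $\N(\omega_FF)\le C\omega_F\,\N F$. Applying (\ref{eq:C0}) to $\omega_F^{1/2}F$ gives
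\[
\E\,\omega_F(\N F)^2\le C\,\E\,\omega_F\big(|DF|^2+\kappa^2|F|^2\big).
\]
So for small $\varepsilon_p$ the term $\fs_1$ in (\ref{eq:energy}) can be absorbed.

The same argument applies to the radial function $\B_2$ of $G$ with gradient $\omega_GG$, whose Hessian lies between $(q-1)\omega_G$ and $\omega_G$. Put
\[
\mathcal E=\omega_F\big(|F'|^2+(\N F)^2\big)+\omega_G\big(|G'|^2+(\N G)^2\big).
\]
We have shown that
\begin{equation}\label{eq:step1}
\int_0^\infty\E\,\mathcal E\;y\,dy\le C\,\E\big(\B_1(F_0)+\B_2(G_0)\big).
\end{equation}

\smallskip
\emph{Step 2: the mixed weight.}
Let $\varrho=(\eta+|G|^2)^{1/2}$. We claim that
\begin{equation}\label{eq:compare}
\theta\le C\omega_F\quad\text{whenever }\theta|F|\ge\varrho\text{ or }|G|^2\le\eta .
\end{equation}
In the first case $|F|\ge|G|_\eta^{q-1}$. Also $\eta'^{-1/2}\ge|G|_\eta^{q-1}$, and $|F|_{\eta'}^2\ge\frac12\min(|F|^2,1/\eta')$. In the second case $|G|_\eta^{2(q-1)}\le2\eta'\le2|F|_{\eta'}^2$. So in both cases $|G|_\eta^{q-1}\le\sqrt2\,|F|_{\eta'}$. As $(q-1)(p-2)=2-q$, this proves the claim.

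If neither condition in (\ref{eq:compare}) holds, then $\theta|F|\le\sqrt2|G|$. Therefore we have everywhere
\begin{equation}\label{eq:zero}
\theta|F|^2\le C\big(\omega_F|F|^2+\omega_G|G|^2\big),\qquad\theta(\N F)^2\le2\theta|DF|^2+C\mathcal E .
\end{equation}

Now take
\[
\B=\theta|F|^2\,\psi\big(\theta^2|F|^2/\varrho^2\big).
\]
As a function of $G$, the weight satisfies $|\nabla\theta|\le C\theta|G|/\varrho^2$ and $|\theta''|\le C\theta/\varrho^2$. On the support of $\B$ we have $\theta|F|\le\sqrt2\varrho$. It follows that
\begin{gather*}
|\partial_F\B|\le C\theta|F|,\qquad|\partial_G\B|\le C\omega_G|G|,\\
|\partial_F^2\B|\le C\theta,\qquad|\partial_F\partial_G\B|\le C,\qquad|\partial_G^2\B|\le C\omega_G .
\end{gather*}
In particular the Hessian is bounded, so (\ref{eq:energy}) applies.

Where $\theta|F|<\varrho$ we have $\partial_F^2\B=2\theta$, and elsewhere (\ref{eq:compare}) is available. Using $\theta\omega_G=1$ on the mixed term, we get in both regions
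\[
\B''(\bar DZ,\bar DZ)\ge\theta|\bar DF|^2-C\mathcal E .
\]
By (\ref{eq:zero}), $\kappa^2|\la\nabla\B,Z\ra|\le C\mathcal E$. Finally
\[
\N(\partial_F\B)\le C(\theta\,\N F+\N G),\qquad\N(\partial_G\B)\le C(\N F+\omega_G\,\N G).
\]
So by (\ref{eq:zero}) again, the terms $\fs_1$ and $\fs_2$ in (\ref{eq:energy}) are at most $C\varepsilon_p\,\E(\theta|DF|^2+\mathcal E)$. Decreasing $\varepsilon_p$ if necessary, we obtain
\begin{equation}\label{eq:step2}
\int_0^\infty\E\,\theta|\bar DF|^2\,y\,dy\le C\,\E\,\B(Z(0))+C\int_0^\infty\E\,\mathcal E\;y\,dy .
\end{equation}

\smallskip
\emph{Step 3: conclusion.}
We have $2|\bar DF||\bar DG|\le\theta|\bar DF|^2+\omega_G|\bar DG|^2$. By (\ref{eq:step1}) and (\ref{eq:step2}), the integral to be estimated is at most
\[
C\,\E\big(\B_1(F_0)+\B_2(G_0)+|G_0|_\eta^{2-q}|F_0|^2\big).
\]
Let $\eta\to0$. Since $F_0$ and $G_0$ are bounded, dominated convergence and Young's inequality bound the limit by $C(\|F_0\|_p^p+\|G_0\|_q^q)$. Replace $(F_0,G_0)$ by $(tF_0,G_0/t)$ and optimise in $t>0$.
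\end{proof}

\section{Meyer's inequality and the $L^p$ Hodge decomposition}\label{sec:main}

We can now prove the main theorem.

\begin{theorem}\label{th:main}
Let $M$ be a compact connected Riemannian manifold without boundary, let $T>0$, and let $1<p<\infty$. There is a constant $C$ such that, for all $f\in\D^{2,1}$,
\[
C^{-1}\|L^{1/2}f\|_p\le\|df\|_p\le C\|L^{1/2}f\|_p .
\]
For $p>2$ this includes the statement that either norm is finite if the other is.
\end{theorem}

\begin{proof}
Let $p'$ be the conjugate exponent. Take $\varepsilon$ from Proposition \ref{pr:bilinear} for the exponent $\max(p,p')$. Then take $\lambda$, $\kappa$, $\sw$ and $\fa$ from Corollary \ref{co:weight}. Let $\A$ be the operator of $\fa$, and put $A=\kappa^2+L$.

Let $g\in\D^{2,1}$, $t\ge0$ and $f=(t+A)^{-1}g$. By Proposition \ref{pr:core}, for every $\Phi\in\D^{2,1}(H)$,
\[
t\,\E\la\sw Df,\Phi\ra+\fa(\sw Df,\Phi)=\E\big(g\,\delta(\sw\Phi)\big)=\E\la\sw Dg,\Phi\ra .
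\]
Thus $\sw D(t+A)^{-1}g=(t+\A)^{-1}\sw Dg$. By the exponential formula and subordination, $\sw D$ also intertwines the heat semigroups, the Poisson semigroups and the inverse square roots of $A$ and $\A$.

Now let $g$ be cylindrical and let $\phi:C_{x_0}\to H$ be bounded and measurable. Put $u(y)=e^{-y\sqrt A}g$ and $V(y)=e^{-y\sqrt{\A^*}}\phi$. From
\[
\A^{-1/2}=4\int_0^\infty\A^{1/2}e^{-2y\sqrt\A}\,y\,dy
\]
and the intertwining relations, we get
\[
\E\la\sw DA^{-1/2}g,\phi\ra=-4\int_0^\infty\E\la\sw Du(y),V'(y)\ra\,y\,dy .
\]
The operator $A$ comes from the scalar form $\fa_0$, and $\A^*$ from the transpose of $\fa$. Both forms are $\varepsilon$-admissible. Apply Proposition \ref{pr:bilinear} with $(F,G)=(u,V)$ if $p\ge2$, and with $(F,G)=(V,u)$ if $p<2$. The right side is then at most $C\|g\|_p\|\phi\|_{p'}$. Since $\sw^{-1}$ is bounded, duality and density give
\begin{equation}\label{eq:shifted}
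\|DA^{-1/2}g\|_p\le C\|g\|_p,\qquad g\in L^2\cap L^p .
\end{equation}

Next we remove the shift $\kappa^2$. The semigroup $e^{-tL}$ is Markovian, so
\[
A^{1/2}-L^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(1-e^{-\kappa^2t})\,e^{-tL}\,t^{-3/2}\,dt
\]
is bounded on $L^p$. By the spectral gap and interpolation,
\begin{equation}\label{eq:decay}
\|e^{-tL}(g-\E g)\|_p\le2e^{-c_pt}\|g\|_p
\end{equation}
for some $c_p>0$. So $L^{-1/2}$ is bounded on the functions in $L^p$ with mean zero. Given $f\in\D^{2,1}$, we may assume that $\E f=0$, and then $\|A^{1/2}f\|_p\le C\|L^{1/2}f\|_p$. With (\ref{eq:shifted}) this proves the right-hand inequality.

For the left-hand inequality, let $g$ be bounded with mean zero. By the case already proved, applied with the exponent $p'$,
\[
\E(g\,L^{1/2}f)=\E\la Df,DL^{-1/2}g\ra\le C\|Df\|_p\|g\|_{p'} .
\]
Since $L^{1/2}f$ has mean zero, the result follows.
\end{proof}

The theorem gives an $L^p$ substitute for the Bakry--\'Emery gradient estimate.

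\begin{corollary}
For $1<p<\infty$, $t>0$ and $f\in\D^{2,1}$,
\[
\|d\,e^{-tL}f\|_p\le Ce^{-c_pt}\|df\|_p,\qquad\|d\,e^{-tL}f\|_p\le Ct^{-1/2}\|f\|_p .
\]
\end{corollary}

\begin{proof}
Replace $d$ by $L^{1/2}$, which commutes with the semigroup. The first bound is then (\ref{eq:decay}). The second holds because a symmetric Markov semigroup is bounded and analytic on $L^p$ \cite{St}.
\end{proof}

Elworthy and Yang \cite[Theorem 6.6]{EY} proved that every $L^2$ one-form $\phi$ on the Bismut tangent spaces is an orthogonal sum $df+d^{1*}\psi$. Here $f\in\D^{2,1}$, and $d^1$ is the exterior derivative of \cite{EL08}.

\begin{corollary}
The orthogonal projection onto exact one-forms extends to a bounded operator on $L^p$ for every $1<p<\infty$. In particular, if $p\ge2$ and $\phi\in L^p$, its Hodge decomposition $\phi=df+d^{1*}\psi$ satisfies
\[
\|df\|_p+\|d^{1*}\psi\|_p\le C\|\phi\|_p .
\]
\end{corollary}

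\begin{proof}
The Riesz transform $\mathcal R=dL^{-1/2}$ maps the functions in $L^2$ with mean zero isometrically onto the exact forms. So the projection is $\mathcal R\mathcal R^*$. By Theorem \ref{th:main}, $\mathcal R$ is bounded on $L^p$ and on $L^{p'}$.
\end{proof}

\begin{remark}
The damped and undamped norms of $df$ are pointwise equivalent, so either may be used in Theorem \ref{th:main}. The operator $L$, however, is that of the damped metric throughout. The undamped operator coincides with it when $M$ is Ricci flat, and is otherwise not treated here. The commutation formula for the undamped gradient has Ricci terms in addition to those of (\ref{eq:CF}), and we have not made these triangular. Nor do we treat Meyer's inequalities of higher order.
\end{remark}

\end{document}
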